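\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Hh}{{\rm H}}
\newcommand{\D}{{\cal D}}
\newcommand{\A}{{\cal A}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dr}{drift}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Rem}{Rem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\title{A remainder of optimal order in the comparison principle for interacting gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We add a remainder to the comparison principle of Agueh, Ghoussoub and Kang. It is the squared $L^1$ distance, modulo translations, between the pressures of the two configurations, with a coefficient of order $1/(n+\gamma)$. Here $n$ is the dimension and $\gamma$ bounds the adiabatic exponent of the gas. The exponent $2$ and the order of the coefficient are optimal. The result covers the Boltzmann entropy, the porous medium energies and every Young function. It yields stability with the optimal dimensional order $1/n$ for the general Euclidean Log-Sobolev inequality, and with the optimal order $1/n^2$ for the anisotropic isoperimetric inequality among all sets of finite perimeter.

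\tableofcontents

\section{Introduction}

Agueh, Ghoussoub and Kang \cite{AGK} derived many geometric inequalities from a single comparison between two configurations of an interacting gas. We determine how far apart the configurations can be when that comparison is almost an equality.

We first recall the framework. Let $\Omega\subset\R^n$ be open, bounded and convex. Let $V,W$ be $C^2$ potentials, with $W$ even, $D^2V\ge\lambda I$ and $D^2W\ge\nu I$. The {\it free energy} of a probability density $\rho$ on $\Omega$ is
\[
\Hh^{F,W}_V(\rho)=\int\Big[F(\rho)+\rho V+\frac12\rho\,(W\star\rho)\Big]dx .
\]
Vanishing potentials are omitted from the notation, and $\Hh^{F,W}_V(\rho_0|\rho_1)=\Hh^{F,W}_V(\rho_0)-\Hh^{F,W}_V(\rho_1)$. The {\it pressure} is $P_F(x)=xF'(x)-F(x)$. We write ${\rm b}(\rho)$ for the barycentre and $W_2$ for the Wasserstein distance. A {\it Young function} $c$ is strictly convex, $C^1$ and superlinear, with $c(0)=0$. Its Legendre transform is $c^*$. Put
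\begin{align*}
\Def(\rho_0,\rho_1)={}&\int\rho_0\Big[c^*\big(-\nabla(F'(\rho_0)+V+W\star\rho_0)\big)+c+x\cdot\nabla(V+W\star\rho_0)\Big]dx\\
&-n\Hh^{P_F}(\rho_0)-\Hh^{F,W}_{V+c}(\rho_0|\rho_1)-\frac{\lambda+\nu}2W_2^2(\rho_0,\rho_1)+\frac\nu2|{\rm b}(\rho_0)-{\rm b}(\rho_1)|^2 .
\end{align*}
The main theorem of \cite{AGK} states that $\Def\ge0$ when $F$ satisfies McCann's condition, which reads $xP_F'\ge(1-\frac1n)P_F\ge0$.

Throughout, $F$ is continuous on $[0,\infty)$ and $C^2$ on $(0,\infty)$, with $F(0)=0$ and
\begin{equation}\label{hyp}
0<P_F(x)\le xP_F'(x)\le\gamma P_F(x)\qquad(x>0)
\end{equation}
for some $\gamma\ge1$. The middle inequality is McCann's condition in all dimensions at once. Examples are $x\ln x$, with $\gamma=1$, and $x^\gamma/(\gamma-1)$. The letters $\kappa$ and $C$ denote positive universal constants, and
\[
\A(f,g)=\inf_{a\in\R^n}\|f-g(\cdot-a)\|_{L^1(\R^n)} .
\]
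Section \ref{s2} contains our main result.\medskip

\noindent{\bf Comparison principle with a remainder:} If $\lambda+\nu\ge0$, then
\begin{equation}\label{main}
\Def(\rho_0,\rho_1)\ \ge\ \Rem(\rho_0,\rho_1):=\frac{\kappa}{n+\gamma}\,\frac{\A\big(P_F(\rho_0),P_F(\rho_1)\big)^2}{\Hh^{P_F}(\rho_0)+\Hh^{P_F}(\rho_1)} .
\end{equation}
Neither density is assumed to be log-concave or close to an equilibrium. We reduce (\ref{main}) to the following inequality, which is proved in section \ref{s3}.\medskip

\noindent{\bf The General Euclidean Log-Sobolev Inequality with a remainder:} If $\rho$ and $e^{-U}$ are probability densities and $U$ is convex, then
\begin{equation}\label{lsi}
\delta(\rho,U):=\int\rho\,U^*\Big(-\frac{\nabla\rho}\rho\Big)dx-\int\rho\ln\rho\,dx-n\ \ge\ \frac\kappa n\,\A(\rho,e^{-U})^2 .
\end{equation}

The closest earlier result is due to Figalli, van Hintum and Tiba \cite[Theorem 1.12]{FHT}. They prove (\ref{lsi}) with a dimensional constant in place of $\kappa/n$, by way of a Pr\'ekopa--Leindler stability estimate whose constant is $n^{O(n)}$. Balogh and Krist\'aly \cite{BK} had treated $U=|x|^q$ under further assumptions on $\rho$. For Gaussian $e^{-U}$ a dimension-free constant is known \cite{DEFFL}. For general $U$ the factor $1/n$ is necessary.

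Section \ref{s4} collects consequences of (\ref{main}) and (\ref{lsi}), among them the following.\medskip

\noindent{\bf The Wulff inequality with a remainder:} If $K$ is a convex body, $E$ has finite perimeter and $|E|=|K|=1$, then the anisotropic perimeter of $E$ satisfies
\begin{equation}\label{wulff}
{\rm Per}_K(E)\ge n\Big(1+\frac\kappa{n^2}\inf_{a}|E\triangle(K+a)|^2\Big).
\end{equation}

Figalli, Maggi and Pratelli \cite{FMP} proved (\ref{wulff}) with a constant of order $n^{17}$ in place of $n^2$. Better powers have been obtained for convex $E$. In that setting Harutyunyan \cite{Ha} conjectured the order $n^2$ and tested it on boxes, and Kolesnikov and Milman \cite{KM} linked it to the logarithmic Brunn--Minkowski conjecture.

The proof uses three outside ideas. The first is Eldan's stochastic localization \cite{El}. We run it on two measures with the same noise, in the spirit of \cite{Le}; see also \cite{ELS}. The second is the recent solution of the Kannan--Lov\'asz--Simonovits (KLS) conjecture \cite{BKL,BaKa}. The third is the sum-of-squares estimate in moment coordinates from the proof of the logarithmic Brunn--Minkowski inequality \cite{OAI}, extended to centred bodies in \cite{LSX}. That estimate is (\ref{tensor}) below, and we include a proof. The new steps are the reduction in section \ref{s2}, a covariance estimate for densities that need not be log-concave, a sharp $L^1$ bound on directional derivatives, and the supermartingale that combines the last two.

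We do not treat the case $\lambda+\nu<0$, nor the fast diffusion energies $x^m/(m-1)$ with $1-\frac1n\le m<1$, both of which are allowed in \cite{AGK}. At the Sobolev endpoint $m=1-\frac1n$, dilations rule out any remainder of the form (\ref{main}).

\section{Basic inequality with a remainder between two configurations}\label{s2}

\begin{theorem}\label{T1}
Assume (\ref{hyp}) and $\lambda+\nu\ge0$. Let $\rho_0,\rho_1$ be probability densities on $\Omega$ with ${\rm supp}\,\rho_0\subset\Omega$, $P_F(\rho_0)\in W^{1,\infty}(\Omega)$ and $\Hh^{P_F}(\rho_1)<\infty$. Then (\ref{main}) holds for every Young function $c$.
\end{theorem}

The proof rests on the next theorem, whose proof is postponed to section \ref{s3}.

\begin{theorem}\label{T2}
Let $U:\R^n\to(-\infty,\infty]$ be convex with $\int e^{-U}=1$. Then (\ref{lsi}) holds for every probability density $\rho\in W^{1,1}(\R^n)$ with $\rho\ln\rho\in L^1$.
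\end{theorem}

\noindent{\bf Proof of Theorem \ref{T1}:} Write $P=P_F$, $p_i=\Hh^P(\rho_i)$ and $\xi=-\nabla P(\rho_0)/\rho_0=-\nabla F'(\rho_0)$. Let $(X,Y)$ be any coupling of $\rho_0$ and $\rho_1$. Taylor's formula for $V$ and $W$ gives, as in \cite{AGK},
\[
\Hh^{0,W}_V(\rho_1|\rho_0)\ge\E\,\nabla(V+W\star\rho_0)(X)\cdot(Y-X)+\frac{\lambda+\nu}2\E|Y-X|^2-\frac\nu2|{\rm b}(\rho_0)-{\rm b}(\rho_1)|^2 .
\]
By Young's inequality and $\lambda+\nu\ge0$, it follows that
\[
\Def\ge\E\,\xi(X)\cdot Y-np_0+\Hh^F(\rho_1)-\Hh^F(\rho_0).
\]
We maximize over couplings and apply Kantorovich duality \cite{Vi}. Given $\epsilon>0$, we obtain a convex function $\phi$, bounded on $\overline\Omega$ and infinite elsewhere, such that
\begin{equation}\label{dual}
\Def+\epsilon\ge\int\rho_0\,\phi^*(\xi)+\int\rho_1\phi-np_0+\Hh^F(\rho_1)-\Hh^F(\rho_0).
\end{equation}

By (\ref{hyp}), $F$ is strictly convex and superlinear. Let $\Pi(t)=\max_{r\ge0}(-tr-F(r))$, and let $\chi(t)$ be the maximizer. Then $\Pi=P(\chi)$ and $\Pi'=-\chi$. The function $\beta=-\ln\Pi$ is convex and non-decreasing, because $\beta'=\chi/P(\chi)$ and $P(x)/x$ is non-decreasing. Adding a constant to $\phi$ does not change (\ref{dual}), so we may assume that $\int\Pi(\phi)=p_0$.

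Set $\sigma=P(\rho_0)/p_0$ and $U=\beta(\phi)+\ln p_0$, which is convex. Where $\rho_0>0$, put $t=-F'(\rho_0)$. Then $\beta'(t)=\rho_0/P(\rho_0)$ and $-\nabla\sigma/\sigma=\beta'(t)\xi$. The inequality $\beta(\phi)\ge\beta(t)+\beta'(t)(\phi-t)$ gives
\[
U^*(-\nabla\sigma/\sigma)-\ln\sigma\le\beta'(t)\big(\phi^*(\xi)+t\big).
\]
Integrating against $P(\rho_0)$, we find $p_0\,\delta(\sigma,U)\le\int\rho_0\phi^*(\xi)-\Hh^F(\rho_0)-(n+1)p_0$. Thus (\ref{dual}) yields
\begin{equation}\label{split}
\Def+\epsilon\ge p_0\,\delta(\sigma,U)+\int\big[F(\rho_1)+\rho_1\phi+\Pi(\phi)\big].
\end{equation}

Since $P(x)/x^\gamma$ is non-increasing, for $x,r>0$ we have
\[
\Big|\frac rx-1\Big|\ge1-\frac{\min(x,r)}{\max(x,r)}\ge\frac{|P(x)-P(r)|}{\gamma\max(P(x),P(r))} .
\]
As $F''=P'/x$, this implies
\[
F(r)+rt+\Pi(t)\ge\int_{\chi(t)}^r\Big(\frac rx-1\Big)P'(x)\,dx\ge\frac{(P(r)-\Pi(t))^2}{2\gamma\,(P(r)+\Pi(t))}.
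\]
Insert this and Theorem \ref{T2} in (\ref{split}). By the Cauchy--Schwarz inequality,
\[
\Def+\epsilon\ge\frac{\kappa\,\A(P(\rho_0),\Pi(\phi))^2}{np_0}+\frac{\|P(\rho_1)-\Pi(\phi)\|_1^2}{2\gamma(p_0+p_1)}\ge\frac{\A(P(\rho_0),P(\rho_1))^2}{(n/\kappa+2\gamma)(p_0+p_1)} .
\]
Let $\epsilon\to0$. \qed

\begin{proposition}[Optimality]\label{sharp}
For $F=x\ln x$, and for each $F=x^\gamma/(\gamma-1)$ with $\gamma>1$, the coefficient in (\ref{main}) cannot exceed $C/(n+\gamma)$, and the exponent $2$ cannot be lowered.
\end{proposition}

\pf Take $V=W=0$ and $K=[-\frac12,\frac12]^n$. Let $E$ be a box of volume one with sides $a_i$, and let $\rho_1$ be bounded and supported in $K$. Take $c(y)=\frac1j\sum_i(2y_i)^j$ with $j$ even. Let $\rho_0$ be a normalized product of squares of smooth unimodal cut-offs. Letting $j\to\infty$ and then $\rho_0\to{\bf 1}_E$, we get
\[
\Def\longrightarrow\sum_ia_i^{-1}-n+\Hh^F(\rho_1)-F(1).
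\]
First let $\rho_1={\bf 1}_K$ and $k=\lfloor n/2\rfloor$. Give $E$ exactly $k$ sides $e^\epsilon$ and $k$ sides $e^{-\epsilon}$, any remaining side being $1$. Then $\Def\sim k\epsilon^2$ as $\epsilon\to0$, while the distance is $2(1-e^{-k\epsilon})\sim2k\epsilon$. Next let $E=K$, and let $\rho_1=1\pm\epsilon$ on two halves of $K$. Then $\Def\sim\gamma\epsilon^2/2$, while the distance is at least $\gamma\epsilon/2$. \qed

\section{The General Euclidean Log-Sobolev Inequality with a remainder}\label{s3}

This section proves Theorem \ref{T2}. We write $\|\cdot\|$ and $\|\cdot\|_{HS}$ for the operator and Hilbert--Schmidt norms, and $|x|_G^2=x\cdot Gx$. For a positive definite matrix $A$, put $\Phi(A)=\tr A-n-\ln\det A\ge0$. A law is {\it isotropic} if it is centred and has covariance $I$. We use the following known results.

\begin{itemize}
\item[(a)] The Brenier map between smooth positive densities on $\R^n$ is a smooth diffeomorphism \cite{CF}.
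\item[(b)] (KLS, \cite{BKL}) Every isotropic log-concave law satisfies $\Var f\le C\,\E|\nabla f|^2$.
\item[(c)] (See \cite{BGVV}.) The one-dimensional marginals of such a law have density at most $1$ and uniform exponential tails. Half-spaces containing $0$ have mass at least $1/e$. The $L^8$ norm of a seminorm is at most $C$ times its $L^2$ norm.
\item[(d)] (Brascamp--Lieb, Cram\'er--Rao) If $0\le A\le D^2Q\le A'$ for constant matrices $A,A'$, then the covariance $\Gamma$ of the probability density $e^{-Q}$ satisfies $A\le\Gamma^{-1}\le A'$.
\item[(e)] (Pisier \cite{Pi}) If $N,N'$ are independent standard Gaussian vectors, $f$ is a smooth map and $h$ is even and convex, then $\E h(f(N)-\E f(N))\le\E h(2Df(N)N')$.
\item[(f)] If $e^{-Q}$ is a smooth centred probability density with $D^2Q\ge\epsilon I$, there is a convex $\psi$ such that $\nabla\psi$ pushes $e^{-\psi}$ forward to $e^{-Q}$ \cite{CK}. Moreover $D^2\psi\le I/\epsilon$ (\cite{Kl}, \cite[Corollary 2.4]{Fa}). By (a), $\nabla\psi$ is a smooth diffeomorphism.
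\item[(g)] (Chernoff \cite{Ch}) On a complete weighted Riemannian manifold, the weighted Laplacian and its square are essentially self-adjoint on $C_c^\infty$.
\end{itemize}

We begin with an approximation. Restrict $U$ to a large compact convex subset of the interior of its domain. This decreases $U^*$ and makes $(r,p)\mapsto rU^*(-p/r)$ Lipschitz, so the first term of $\delta$ becomes continuous on $W^{1,1}$. Next cut off $\rho$ and convolve it with a narrow Gaussian. Then replace $U$ by a Moreau envelope, which adds $\epsilon|\cdot|^2/2$ to $U^*$. Finally add $\epsilon|x|^2$ to $U$ and mollify with an even kernel; both operations decrease $U^*$. After normalization, each step changes the densities arbitrarily little in $L^1$ and increases $\delta$ arbitrarily little.

We may therefore assume that $u=-\ln\rho$ and $U$ are smooth with bounded Hessians, that $D^2U\ge\epsilon I$, and that $u\ge\epsilon|x|^2-1/\epsilon$. Then
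\[
\delta=\int\Psi\rho,\qquad\Psi=U^*(\nabla u)-x\cdot\nabla u+u,
\]
and $\Psi$ has at most quadratic growth.

\subsection{States and their deficits}

A {\it state} is a pair of probability densities $(\sigma,\pi)=(e^{-u-\tilde q},e^{-U-q})$, where $\tilde q$ and $q$ are quadratic polynomials with the same Hessian $G\ge0$. Let $m$ and $\Gamma$ be the barycentre and covariance of $\pi$. Put $M={\rm b}(\sigma)-m$, and let $\ell=\tilde q-q$, which is affine. Define
\begin{gather*}
\D=\int\Psi\sigma+\ell(m)-\tfrac12|M|_G^2,\qquad\Delta=\Gamma^{-1/2}\Cov(\sigma)\Gamma^{-1/2}-I,\\
R=\Gamma^{1/2}G\,\Gamma^{1/2},\qquad\vartheta=n-\tr R=\int\nabla U\cdot(x-m)\,\pi .
\end{gather*}
By (d), $0\le R\le I$. The numbers $\D$, $\vartheta$ and the eigenvalues of $R$, $\Delta$ are invariant under a common affine change of variables. The state $(\rho,e^{-U})$ has $\D=\delta$.

For $s>0$, let $\sigma_s,\pi_s$ be the convolutions of $\sigma,\pi$ with the Gaussian of covariance $sI$. Let $T(x)=x+v(x)$ be the Brenier map from $\sigma_s$ to $\pi_s$. Take $X_s$ with law $\sigma_s$, and put $Y_s=T(X_s)$. The conditional densities
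\[
\sigma'\propto\sigma\,e^{-|x-X_s|^2/2s},\qquad\pi'\propto\pi\,e^{-|x-Y_s|^2/2s}
\]
form a random state with $G'=G+I/s$. Its quantities are marked with a prime.

\begin{lemma}\label{L1}
The Brenier coupling $(X,Y)$ of a state satisfies $\E|X-Y-M|_G^2\le2\D$. In particular, $\D\ge0$. Moreover, with $r=M'+v(X_s)$,
\begin{equation}\label{chain}
\E\Big[\D'+\Phi(DT(X_s))+\frac{|r|^2}{2s}+\frac12|M'-M|_G^2\Big]=\D .
\end{equation}
\end{lemma}

\pf By the definition of $U^*$, for all $x,y$,
\[
\ln\pi(y)-\ln\sigma(x)-\nabla\ln\sigma(x)\cdot(y-x)\le\Psi(x)+\ell(y)-\tfrac12|x-y|_G^2 .
\]
Take $(x,y)=(X,Y)$, where $Y=T_0(X)$ and $T_0$ is the Brenier map. By the Monge--Amp\`ere equation and an integration by parts, the left side has mean $\E\Phi(DT_0)\ge0$. (The integration by parts is justified by cut-offs, since ${\rm div}\,T_0\ge0$.) The right side has mean $\D-\frac12\E|X-Y-M|_G^2$.

For (\ref{chain}), the equation $\sigma_s=\pi_s(T)\det DT$ gives
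\[
\ell'(y)=\ell(y)+\ln\det DT(X_s)+\frac{|y-X_s|^2-|y-Y_s|^2}{2s}.
\]
Put $\alpha={\rm b}(\sigma')-X_s=s\nabla\ln\sigma_s(X_s)$. Then $m'-X_s=\alpha-M'$ and $m'-Y_s=\alpha-r$, so
\[
|m'-X_s|^2-|m'-Y_s|^2-|M'|^2=2\alpha\cdot v(X_s)-|r|^2 .
\]
Now take expectations, using $\E\,\alpha\cdot v(X_s)=-s\,\E\,{\rm div}\,v(X_s)$, $\E\sigma'=\sigma$ and $\E\pi'=\pi$. \qed

The next lemma compares the two covariances, although $\sigma$ need not satisfy any dimension-free Poincar\'e inequality.

\begin{lemma}\label{L2}
If $G>0$, then $\|\Delta\|_{HS}\le C\big(\sqrt\D+\D\,\|R^{-1}\|\big)$.
\end{lemma}

\pf Make $\pi$ isotropic, so that $R=G$, and take $s=1$. Conditionally on $X_1$, let $(X,Y)$ be the Brenier coupling of $(\sigma',\pi')$. Then $X$ has law $\sigma$, and $X_1-X$ is a standard Gaussian vector independent of $X$. The same holds for $Y$, $\pi$ and $Y_1-Y$. Put $Z=X-Y$. Since $\E[Z|X_1]=M'$, Lemma \ref{L1} gives
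\begin{equation}\label{three}
\E|Z-M|_G^2+\E|Z+v(X_1)|^2+2\,\E\Phi(DT(X_1))\le2\D .
\end{equation}
Write $\zeta\approx\zeta'$ when $\E\min(1,|\zeta-\zeta'|^2)\le C\D$. Thus $v(X_1)\approx Y-X$.

{\it Step 1.} Let $\overline T(x)=\E\,T(x+N)$, with $N$ standard Gaussian. Apply (e) to $v(x+\cdot)$ with $h(z)=\sqrt{1+|z|^2}-1$. Jensen's inequality and a comparison of eigenvalues give
\[
\E\,h(2AN')\le\sqrt{1+4\|A\|_{HS}^2}-1\le C\,\Phi(I+A)
\]
for symmetric $A>-I$. Hence $v(X_1)\approx\overline T(X)-X$, and so $Y\approx\overline T(X)$.

{\it Step 2.} Call $x$ {\it good} if $\Prob(DT(x+N)\ge\frac12I)\ge\frac12$. By (\ref{three}), $X$ is good with probability at least $1-C\D$. If $x$ is good and $|a|\le1$, the Cauchy--Schwarz inequality gives $\Prob(DT(x+a+N)\ge\frac12I)\ge1/(4e)$. Integrate along the segment from $x$ to $x^\dagger$, and use $DT\ge0$. This shows that
\[
|\overline T(x^\dagger)-\overline T(x)|\ge\frac{\min(1,|x^\dagger-x|)}{8e}\qquad\mbox{for good $x$ and all $x^\dagger$.}
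\]
Let $(X^\dagger,X_1^\dagger)$ be a copy of $(X,X_1)$, conditionally independent of it given $Y$. By Step 1, $\overline T(X)\approx Y\approx\overline T(X^\dagger)$. Therefore $X\approx X^\dagger$, and consequently $v(X_1)\approx v(X_1^\dagger)$.

{\it Step 3.} For bounded $f$, Bessel's inequality gives $|\nabla_y\E f(y+N)|^2\le\Var f(y+N)$. By (b), it follows that
\[
\Var f(Y_1)\le C\,\E\Var(f(Y_1)\,|\,Y).
\]
Apply this to $f=\exp(i\,\omega\cdot v\circ T^{-1})$, and average over a standard Gaussian vector $\omega$. The mean of $|e^{i\omega\cdot z}-e^{i\omega\cdot z'}|^2$ is $2(1-e^{-|z-z'|^2/2})$, which is comparable to $\min(1,|z-z'|^2)$. Let tildes denote a fully independent copy. Step 2 now yields $v(X_1)\approx v(\tilde X_1)$, that is, $Z\approx\tilde Z$.

{\it Step 4.} Let $\upsilon=\E|Z-M|^2$, so that $\upsilon\le2\D\|R^{-1}\|$ by (\ref{three}). For symmetric $A$ with $\|A\|_{HS}=1$,
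\[
\tr(A\Delta)=\E\,(Z-\tilde Z)\cdot A(Y-\tilde Y)+\E\,(Z-M)\cdot A(Z-M).
\]
The last term is at most $\upsilon$. Split the first according to whether $|Z-\tilde Z|\le1$. By (c), $AY$ has $L^4$ norm at most $C$. H\"older's inequality and Step 3 then bound the first term by $C\sqrt\D+C\sqrt\upsilon\,\D^{1/4}\le C(\sqrt\D+\upsilon)$. \qed

\subsection{Directional derivatives of log-concave densities}

\begin{lemma}\label{L3}
Let $U_1,U_2$ be finite convex functions on $\R^d$ of at most quadratic growth. Assume that $e^{-U_1-U_2}$ is a probability density, with barycentre $m$ and covariance $\Gamma$. Then, under this law and for every $\theta\in\R^d$,
\[
\big|\E\,\partial_\theta U_1-\Cov(U_1,\theta\cdot\Gamma^{-1}x)\big|^2\le(\theta\cdot\Gamma^{-1}\theta)\ \E\big[\nabla U_1\cdot(x-m)\big].
\]
\end{lemma}

\pf Mollify, add $\epsilon|x|^2$ to $U_2$, and change variables. By dominated convergence, we may assume that $U_1,U_2$ are smooth, that $Q=U_1+U_2$ is uniformly convex, and that $e^{-Q}$ is isotropic.

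With $\psi$ as in (f), put $z=\nabla\psi^*(x)$, $g=D^2\psi^*$ and $\tau=g^{-1}$. Let $g_{ijk}=\partial_kg_{ij}$. Subscripts on scalar functions denote derivatives in $x$, and repeated indices are summed. Set $\partial_j^*=\partial_j-Q_j$ and $Lf=-\partial_j^*(\tau^{ij}f_i)$. Differentiating $\ln\det g=x\cdot z-\psi^*-Q$ once and twice gives
\begin{equation}\label{MA}
\partial_j^*\tau^{ij}=-x^i,\qquad Q_{ij}=Lg_{ij}+g_{ij}+\tau^{ac}\tau^{bd}g_{abi}g_{cdj}.
\end{equation}
Thus $Lf=-\tau^{ij}f_{ij}+x\cdot\nabla f$, $Lx^i=x^i$ and $Lz_i=Q_i$. The metric $g$ is complete because $\tau$ is bounded. Hence (g) applies to $L$. Below, norms of tensors are taken in the metric $g$.

For smooth $w$, let ${\sf H}(w)$ be the Hessian of $w$ in the variables $z$. The field $J=\tau\nabla w$ satisfies $\partial_kJ^i={\sf H}^{ij}g_{jk}$. For $w\in C_c^\infty$, two integrations by parts give
\begin{equation}\label{boch}
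\E(Lw)^2=\E|{\sf H}(w)|^2+\E\,Q_{ij}J^iJ^j\ge\E|{\sf H}(w)|^2 .
\end{equation}
By (g), the inequality extends to all smooth $w$ with $w,Lw\in L^2$.

Now let $f\in C_c^\infty$, $w=(L-1)f$ and ${\sf B}=\tau(D^2f)\tau$. From (\ref{MA}) we get $\partial_l^*{\sf B}^{il}=-J^i$. Hence
\begin{equation}\label{dd}
\E[h\,Lw]=\E\tr({\sf B}\,D^2h)\qquad\mbox{for every smooth }h.
\end{equation}
The estimate that we borrow from \cite{OAI} is
\begin{equation}\label{tensor}
{\cal C}:=\E\tr(D^2Q\,{\sf B}g{\sf B})\le\E|{\sf H}(w)|^2 .
\end{equation}
To prove it, we compute integrands in linear coordinates for which $g=I$ at the point considered. Put ${\sf T}=D^3f$ and ${\sf P}_{ikl}=f_{ia}g_{akl}$. Write ${\sf P}={\sf S}+{\sf N}$, where ${\sf S}$ is the full symmetrization. As ${\sf P}$ is symmetric in its last two indices,
\[
|{\sf P}|^2=|{\sf S}|^2+|{\sf N}|^2,\qquad{\sf P}_{ikl}{\sf P}_{lik}=|{\sf S}|^2-\tfrac12|{\sf N}|^2 .
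\]
Multiply $\partial_kJ^i=-\partial_l^*\partial_k{\sf B}^{il}+Q_{kl}{\sf B}^{il}$ by ${\sf B}^{kj}g_{ji}$ and integrate by parts. We have $\partial_k{\sf B}^{il}={\sf T}_{ikl}-{\sf P}_{ikl}-{\sf P}_{lik}$ and $\partial_l({\sf B}^{kj}g_{ji})={\sf T}_{ikl}-{\sf P}_{ikl}$. Therefore
\[
\E\,{\sf H}\cdot{\sf B}={\cal C}+\E\big[|{\sf T}|^2-3{\sf T}\cdot{\sf S}+2|{\sf S}|^2+\tfrac12|{\sf N}|^2\big].
\]
Next test the second identity in (\ref{MA}) against ${\sf B}g{\sf B}$. After an integration by parts, its three terms contribute $2{\sf T}\cdot{\sf S}-2|{\sf P}|^2-{\sf P}_{ikl}{\sf P}_{lik}$, $|{\sf B}|^2$ and $|{\sf P}|^2$ respectively. So
\[
{\cal C}=\E\big[|{\sf B}|^2+2{\sf T}\cdot{\sf S}-2|{\sf S}|^2-\tfrac12|{\sf N}|^2\big].
\]
The two identities combine to give (\ref{tensor}):
\[
\E|{\sf H}|^2\ge\E\big[2{\sf H}\cdot{\sf B}-|{\sf B}|^2\big]={\cal C}+\E\big[2|{\sf T}-{\sf S}|^2+\tfrac12|{\sf N}|^2\big].
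\]

We have $0\le D^2U_1\le D^2Q$ and, by (\ref{MA}), $\E\tr(\tau D^2U_1)=\E\,x\cdot\nabla U_1$. Thus (\ref{dd}), the Cauchy--Schwarz inequality and (\ref{tensor}) give
\begin{equation}\label{cs}
|\E[U_1Lw]|^2\le\E[x\cdot\nabla U_1]\ \E|{\sf H}(w)|^2 .
\end{equation}

We extend (\ref{cs}) to $w_*=\theta\cdot(z-x)$. Taking $h=f$ in (\ref{dd}) gives $\E[fL(L-1)f]=\E|{\sf B}|^2$. By (g), $C_c^\infty$ is a core for $L(L-1)$, so the kernel of this operator consists of affine functions. The function $Lw_*=\partial_\theta Q-\theta\cdot x$ is orthogonal to all affine functions. Hence there are $w_j\in(L-1)C_c^\infty$ with $Lw_j\to Lw_*$ in $L^2$. By (\ref{boch}), ${\sf H}(w_j)\to{\sf H}(w_*)$ in $L^2$, and (\ref{cs}) holds for $w_*$.

Finally, ${\sf H}(\theta\cdot z)=0$, so (\ref{boch}) gives $\E|{\sf H}(w_*)|^2=\E|{\sf H}(\theta\cdot x)|^2\le|\theta|^2$. Also $\E[U_1Lw_*]=\E\,\partial_\theta U_1-\E[U_1\,\theta\cdot x]$. \qed

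\begin{lemma}\label{L4}
In every state, $\E_\pi|\partial_\theta U-\E_\pi\partial_\theta U|\le C\sqrt\vartheta\,|\Gamma^{-1/2}\theta|$.
\end{lemma}

\pf Assume that $\pi$ is isotropic and $|\theta|=1$. We may move any affine function from $U$ to $q$. It suffices to bound $\E_\pi|\partial_\theta U|$ after doing so.

If $\vartheta\le1$, arrange that $U(0)=0$ and $\nabla U(0)=0$. Then $U\ge0$ and $\E_\pi U\le\vartheta$. For $|y|\le\frac1{10}$, the set $\{U\ge U(y)\}$ contains a half-space through $y$, whose mass is at least $\frac14$ by (c). Thus $U(y)\le4\vartheta$. Convexity gives $y\cdot\nabla U(x)\le x\cdot\nabla U(x)+U(y)$. Taking $y=\pm\theta/10$, we obtain $\E_\pi|\partial_\theta U|\le50\,\vartheta$.

If $\vartheta>1$, arrange that $\E_\pi[xU]=0$. The convex function $U_+(x)=\min_{r\ge0}U(x+r\theta)$ equals $U$ where $\partial_\theta U\ge0$ and is strictly smaller elsewhere. Apply Lemma \ref{L3} in $\R^{n+1}$, in the direction $(\theta,0)$, to
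\[
U_1=j\,(U_+(x)-t)_+,\qquad U_2=q(x)+t+j\,(U(x)-t)_++{\rm const}.
\]
As $j\to\infty$, the law converges with all its moments to that of $(Y,U(Y)+\zeta)$. Here $Y$ has law $\pi$ and $\zeta$ is an independent standard exponential variable. The limiting covariance is block diagonal. Integrating first in $t$, we find that $\E U_1^2\to0$ and that, for affine $h$,
\[
\E[h\,\nabla U_1]\longrightarrow\tfrac12\,\E_\pi\big[{\bf 1}_{\{\partial_\theta U>0\}}\,h(x,U(x))\,(\nabla U,-1)\big].
\]
Consequently
\[
\big(\E_\pi(\partial_\theta U)_+\big)^2\le2\,\E_\pi\Big[{\bf 1}_{\{\partial_\theta U>0\}}\big(x\cdot\nabla U-U+\E_\pi U+1\big)\Big]\le2(\vartheta+1).
\]
The last step holds because $x\cdot\nabla U-U\ge-U(0)\ge-\E_\pi U$. The same bound applies to $-\theta$. \qed

\subsection{Localization of a state}

\begin{proposition}\label{P}
Let $0<\eta\le1$. Let $(\sigma_0,\pi_0)$ be a state with $G_0>0$, $\D_0\le\eta^2/n$ and $\|R_0^{-1}\|\le C_0\,n\eta^{-1/2}$, where $C_0$ is universal. Then $\|\sigma_0-\pi_0(\cdot-M_0)\|_1\le C\eta$.
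\end{proposition}

\pf From now on, the subscript $t$ denotes time. With one Brownian motion $B$, solve
\[
d\pi_t=\pi_t\,(x-m_t)\cdot\Gamma_t^{-1/2}dB,\qquad d\sigma_t=\sigma_t\,(x-m_t-M_t)\cdot\Gamma_t^{-1/2}dB .
\]
This is a stochastic differential equation, with locally Lipschitz coefficients, for the coefficients of $q$ and $\tilde q$. The pair remains a state, with $dG=\Gamma^{-1}dt$. By (d), $G\le\Gamma^{-1}\le G+\sup\|D^2U\|\,I$. Hence $G_t\ge e^tG_0$, and $G_t$ grows at most exponentially. The barycentres grow at most linearly in the linear coefficients of $q$ and $\tilde q$, so there is no explosion.

{\it Step 1: the dynamics.} Let $K_k=\E_\pi[\zeta_k\,\zeta\otimes\zeta]$, where $\zeta=\Gamma^{-1/2}(x-m)$. For a unit vector $\theta$, put $K_\theta=\sum_k\theta_kK_k$. By (b),
\[
\|K_\theta\|_{HS}^2\le\Var(\zeta\cdot K_\theta\zeta)^{1/2}\le C\|K_\theta\|_{HS}.
\]
Since $\|K_\theta\|_{HS}^2=\sum_k|K_k\theta|^2$, this says that $\sum_kK_k^2\le CI$. It\^o's formula gives $dM=\Gamma^{1/2}\Delta\,dB$ and
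\begin{align*}
d\Gamma&=\Gamma^{1/2}\Big(\sum K_k\,dB_k-I\,dt\Big)\Gamma^{1/2},\\
d\Gamma^{-1}&=\Gamma^{-1/2}\Big(-\sum K_k\,dB_k+\big(I+\sum K_k^2\big)dt\Big)\Gamma^{-1/2}.
\end{align*}
Write $\dr$ for the coefficient of $dt$. We claim that
\begin{equation}\label{drifts}
\dr\vartheta=-\vartheta,\qquad\dr\D=-\tfrac12\tr(\Delta R\Delta).
\end{equation}
The first identity follows from $\vartheta=n-\tr(G\Gamma)$. For the second, note that
\[
d\ell(x)=M\cdot\Gamma^{-1/2}dB+\tfrac12\big(|x-m-M|_{\Gamma^{-1}}^2-|x-m|_{\Gamma^{-1}}^2\big)dt .
\]
So $\nabla\ell$ has finite variation and $\dr\ell(m)=\frac12|M|_{\Gamma^{-1}}^2$. On the other hand, $\dr|M|_G^2=|M|_{\Gamma^{-1}}^2+\tr(\Delta R\Delta)$, and $\int\Psi\sigma_t$ is a local martingale. This proves (\ref{drifts}). In particular, $\E\vartheta_t\le ne^{-t}$, and $\D_t$ is a non-negative supermartingale.

{\it Step 2: small eigenvalues.} Put $S=R^{-1}$. By the bounds on $\Gamma^{-1}$ above, $S$ is a bounded process. For an integer $p\ge2$, apply It\^o's formula to $\tr S^p=\tr(G^{-1}\Gamma^{-1})^p$:
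\[
\dr\tr S^p=-p\tr S^{p+1}+p\tr\Big(S^p\big(I+\sum_kK_k^2\big)\Big)+\frac p2\sum_{j=1}^{p-1}\sum_k\tr(S^jK_kS^{p-j}K_k).
\]
Since $\tr(S^jK_kS^{p-j}K_k)\le\tr(S^pK_k^2)$, this is at most $-p\tr S^{p+1}+Cp^2\tr S^p$. By Jensen's inequality, $y=(\E\tr S^p/n)^{1/p}$ satisfies $y'\le-y^2+Cpy$. Hence
\[
y(t)\le Cp+\frac2{t+1/y(0)} .
\]
Choose $p=8+\lceil\ln n\rceil$, so that $(\E\|S_t\|^8)^{1/8}\le e\,y(t)$. Put $\bar\vartheta=\min(\vartheta,1)$ and $\Xi=\int_0^\infty\bar\vartheta\,\|S\|^2dt$. The inequalities of Minkowski and H\"older give
\[
(\E\,\Xi^2)^{1/2}\le C\int_0^\infty\min(1,ne^{-t})^{1/4}\,y^2\,dt\le C(y(0)+p^3)\le Cn\eta^{-1/2}.
\]
Therefore $\Theta_t=\int_0^t\bar\vartheta\,\D\,\|S\|^2$ satisfies
\begin{equation}\label{rare}
\Prob(\Theta_\infty\ge1)\le\Prob\big(\sup_t\D_t\ge\eta/n\big)+\Prob(\Xi\ge n/\eta)\le C\eta .
\end{equation}

{\it Step 3: following the translation.} Define $a_t$ by $a_0=M_0$ and $da=\Lambda(M-a)\,dt$. Put $\omega=\Gamma^{-1/2}(M-a)$, and let $\Delta_k$ be the $k$-th column of $\Delta$. If $\Lambda$ is a large universal constant, then
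\begin{equation}\label{track}
\dr|\omega|^2=\sum_k|\Delta_k-K_k\omega|^2+(1-2\Lambda)|\omega|^2\le2\|\Delta\|_{HS}^2-|\omega|^2 .
\end{equation}
Fix a smooth Lipschitz function $\varphi:\R^n\to[0,1]$, and let $\varphi_t=\int\varphi(x+a_t)\,\pi_t(x)\,dx$. Since $a$ has finite variation, $d\varphi_t=\alpha\cdot dB+h\,dt$, where $\alpha=\E_\pi[\varphi(x+a)\zeta]$. An integration by parts gives
\[
h=\Lambda\,\E_\pi\big[\partial_{M-a}\varphi(x+a)\big]=\Lambda\Cov_\pi\big(\varphi(x+a),\partial_{M-a}U\big)+\Lambda\,\alpha\cdot R\,\omega .
\]
By Lemma \ref{L4}, there is a universal constant $C_1$ such that
\begin{equation}\label{gain}
|h|\le C_1\sqrt{\vartheta+|\alpha|^2}\;|\omega| .
\end{equation}

{\it Step 4: a supermartingale.} For a large universal constant $C_2\ge4$, put
\[
{\cal H}=1+\vartheta+\varphi_t(1-\varphi_t),\qquad{\cal E}=|\omega|^2+C_2\D+\eta^2/n,\qquad{\cal B}=e^{-\Theta}\sqrt{{\cal H}{\cal E}} .
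\]
Then $\dr{\cal H}\le-\vartheta-|\alpha|^2+|h|$ and $\bar\vartheta\,{\cal H}\le3\vartheta$. Since $I-R\le\bar\vartheta I$, formulas (\ref{drifts}), (\ref{track}) and Lemma \ref{L2} give
\[
\dr{\cal E}\le-|\omega|^2+2\bar\vartheta\,\|\Delta\|_{HS}^2\le-|\omega|^2+\tfrac16\,\bar\vartheta\,{\cal E}\,\big(1+\D\|S\|^2\big).
\]
The function $\sqrt{{\cal H}{\cal E}}$ is concave, so its It\^o correction is non-positive. The factor $e^{-\Theta}$ absorbs the term containing $\|S\|^2$. Using ${\cal H}\ge1$, we obtain
\[
\dr{\cal B}\le\frac{\cal B}2\Big[-\frac{\vartheta+|\alpha|^2}{2{\cal H}}-\frac{|\omega|^2}{\cal E}+\frac{|h|}{\cal H}\Big]
\le\frac{e^{-\Theta}}2\Big[-\sqrt{2(\vartheta+|\alpha|^2)}\,|\omega|+|h|\sqrt{\cal E}\Big].
\]
Let $t_*$ be the first time at which $\Theta\ge1$ or ${\cal E}\ge C_1^{-2}$. By (\ref{gain}), $\dr{\cal B}\le-|h|/C$ before $t_*$. Moreover ${\cal B}_0\le C\eta$. On the event $\{t_*<\infty,\ \Theta_{t_*}<1\}$ we have ${\cal B}_{t_*}\ge1/(eC_1)$. Optional stopping and (\ref{rare}) therefore give
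\[
\E\int_0^{t_*}|h|\,dt\le C\eta,\qquad\Prob(t_*<\infty)\le C\eta .
\]

On $\{t<t_*\}$, both $\D_t$ and $|\omega_t|$ are bounded by $C$. Lemma \ref{L1} and $\Gamma_t\le G_t^{-1}$ then show that $W_2(\sigma_t,\pi_t(\cdot-a_t))\le C\|G_t^{-1}\|^{1/2}$, which tends to $0$. Since $\int\varphi\,\sigma_t$ is a bounded martingale,
\[
\int\varphi\,\sigma_0-\varphi_0=\E\Big[\int\varphi\,\sigma_{t\wedge t_*}-\varphi_{t\wedge t_*}\Big]+\E\int_0^{t\wedge t_*}h .
\]
Letting $t\to\infty$, we bound this by $C\eta$, with $C$ independent of $\varphi$. Take the supremum over $\varphi$. \qed

\noindent{\bf Proof of Theorem \ref{T2}:} By affine invariance, assume that $\mu=e^{-U}$ is isotropic. Fix $\eta>\sqrt{3n\delta}$. We show that $\A(\rho,\mu)\le C\eta$, and for this we may suppose $\eta$ smaller than a universal constant.

Apply (\ref{chain}) to the state $(\rho,\mu)$ with $s=n\eta^{-1/2}$. Since $\E|Y_s|^2\le2ns$, Markov's inequality provides a realization for which
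\[
\D'+\Phi(DT(X_s))+\frac{|r|^2}{2s}\le\frac{\eta^2}n,\qquad|Y_s|^2\le6ns .
\]
We have $\pi'\propto\mu e^f$, where $f(y)=y\cdot Y_s/s-|y|^2/2s$. By (c), $\|f\|_{L^4(\mu)}\le C\eta^{1/4}$ and $\int e^f\mu\le2$. Thus $\pi'\ge\mu/(2e)$ outside the set $\{f<-1\}$, whose $\mu$-measure is at most $C\eta$. Since the marginals of $\mu$ have density at most $1$, it follows that $\Gamma'\ge I/C$. Hence $\|R'^{-1}\|\le Cs$, and Proposition \ref{P} gives $\|\sigma'(\cdot+M')-\pi'\|_1\le C\eta$.

It remains to return to $(\rho,\mu)$. By construction,
\[
\frac{\rho(y+M')}{\mu(y)}=\frac{\sigma'(y+M')}{\pi'(y)}\,e^{k(y)},\qquad k(y)=\ln\det DT(X_s)+\frac{r\cdot(y-Y_s)}s+\frac{|r|^2}{2s}.
\]
Here $|\ln\det DT|\le C\sqrt{n\Phi(DT)}\le C\eta$, because $\Phi(DT)\le1$. Also $|r|(1+|Y_s|)/s\le C\eta$. So $\int|k|\mu\le C\eta$. Using $(1-ab)_+\le(1-a)_++(1-b)_+$ for $a,b\ge0$, we conclude that
\[
\int\big(\mu-\rho(\cdot+M')\big)_+\le\int|k|\mu+\mu(f<-1)+2e\,\|\sigma'(\cdot+M')-\pi'\|_1\le C\eta .
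\]
The left side equals $\frac12\|\mu-\rho(\cdot+M')\|_1$. \qed

\section{Geometric inequalities with a remainder}\label{s4}

\subsection{Sobolev and Log-Sobolev inequalities}

\begin{corollary}[General Sobolev inequality]
Under the hypotheses of Theorem \ref{T1} with $V=W=0$,
\[
\Hh^{F+nP_F}(\rho_0)+\Rem(\rho_0,\rho_1)\le\int\rho_0\,c^*(-\nabla F'(\rho_0))\,dx+\Hh^F_c(\rho_1).
\]
\end{corollary}

This is (\ref{main}) rearranged. Let $F=x^\gamma/(\gamma-1)$ with $\gamma>1$, let $c$ be a power of a norm, and let $\rho_1$ minimize $\Hh^F_c$. One then obtains a quadratic remainder for the sharp Gagliardo--Nirenberg inequalities with compactly supported extremals, with a coefficient independent of the norm.

\begin{corollary}[Log-Sobolev inequality with interaction potentials]
Under the hypotheses of Theorem \ref{T1}, if $\lambda+\nu>0$, then
\[
\Hh^{F,W}_V(\rho_0|\rho_1)-\frac\nu2|{\rm b}(\rho_0)-{\rm b}(\rho_1)|^2+\Rem(\rho_0,\rho_1)\le\frac{\int\rho_0|\nabla(F'(\rho_0)+V+W\star\rho_0)|^2}{2(\lambda+\nu)} .
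\]
\end{corollary}

\pf Apply Theorem \ref{T1} with $c=\frac{\lambda+\nu}2|x|^2$ and the confinement potential $V-c$. Expand the square in $c^*$, and use $\int x\cdot\nabla P_F(\rho_0)=-n\Hh^{P_F}(\rho_0)$. \qed

\begin{corollary}[Euclidean $p$-Log Sobolev inequality]
Let $\|\cdot\|$ be a norm on $\R^n$ with dual norm $\|\cdot\|_*$. Let $p>1$, $q=p/(p-1)$ and ${\cal L}=\int e^{-\|x\|^q/q}dx$. Let $f\in W^{1,p}(\R^n)$ satisfy $\int|f|^p=1$ and $|f|^p\ln|f|\in L^1$. With $t^p=\frac{p^p}n\int\|\nabla f\|_*^p$, we have
\[
\int|f|^p\ln|f|^p+\frac\kappa n\,\A\Big(|f|^p,\frac{t^n}{\cal L}e^{-\|tx\|^q/q}\Big)^2\le\frac np\ln\Big(\frac{p^p}{ne^{p-1}{\cal L}^{p/n}}\int\|\nabla f\|_*^p\Big).
\]
\end{corollary}

\pf Use (\ref{lsi}) with $\rho=|f|^p$ and $U=\|tx\|^q/q+\ln({\cal L}/t^n)$. \qed

\subsection{The anisotropic isoperimetric inequality}

Let $h_K$ be the support function of a convex body $K$. For a set $E$ of finite perimeter with outer normal $\nu_E$, put ${\rm Per}_K(E)=\int_{\partial^*E}h_K(\nu_E)$.

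\begin{corollary}[Wulff inequality]
Inequality (\ref{wulff}) holds for every set $E$ of finite perimeter with $|E|=|K|=1$. The order $n^{-2}$ is optimal.
\end{corollary}

\pf By truncation and rescaling, assume that $E$ is bounded. Let $U=0$ on $K$ and $U=\infty$ elsewhere, so that $U^*=h_K$. If $\rho$ is a mollification of ${\bf 1}_E$, then $\int h_K(-\nabla\rho)\le{\rm Per}_K(E)$. As the mollifier shrinks, $\rho\to{\bf 1}_E$ in $L^1$ and $\int\rho\ln\rho\to0$. Theorem \ref{T2} gives
\[
{\rm Per}_K(E)-n\ge\frac\kappa n\inf_a|E\triangle(K+a)|^2 .
\]
The boxes in Proposition \ref{sharp} show optimality. \qed

\end{document}
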